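# Weak solutions of the three-dimensional compressible Navier–Stokes equations for γ > 7/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional isentropic compressible Navier–Stokes equations have global weak solutions, for arbitrary finite-energy data, whenever $\gamma>7/6$. The result holds on the torus and in bounded domains with the no-slip condition. The classical range is $\gamma>3/2$, and it was recently extended to $\gamma>4/3$. We also show that Serre's inviscid gain of integrability survives viscosity up to an arbitrarily small loss: $\rho\in L^{\gamma+\theta}_{\rm loc}$ for every $\theta<1/3$.

## 1. Introduction

Let $\Omega$ be $\mathbb T^3$ or a smooth bounded domain in $\mathbb R^3$. In $Q=(0,T)\times\Omega$ we consider

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+(\lambda+\mu)\nabla\operatorname{div}u,
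\end{aligned}\tag{1}
$$

with $u=0$ on $\partial\Omega$. Here $\mu>0$ and $3\lambda+2\mu\ge0$, and we put $\nu=2\mu+\lambda$. The pressure is
$$p(\rho)=a\rho^\gamma+\delta\rho^3,\qquad a>0,\quad\gamma>1,\quad\delta\ge0.$$
The case of interest is $\delta=0$; positive $\delta$ is used only for approximation. The initial density and momentum satisfy

$$0\le\rho_0\in L^\gamma,\qquad \rho_0\not\equiv0,\qquad m_0=0\text{ on }\{\rho_0=0\},\qquad |m_0|^2/\rho_0\in L^1.\tag{2}$$

The energy and the dissipation are
$$\mathcal E=\int_\Omega\Big(\frac{\rho|u|^2}{2}+\frac{a\rho^\gamma}{\gamma-1}+\frac{\delta\rho^3}{2}\Big),\qquad \mathcal D=\int_\Omega\big(\mu|\nabla u|^2+(\lambda+\mu)(\operatorname{div}u)^2\big).$$

**Definition.** A *weak solution* is a pair $\rho\ge0$, $u\in L^2(0,T;H^1_0(\Omega))$, with $H^1_0=H^1$ on the torus, such that:

1. $\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E_0$ for a.e. $t$, where $\mathcal E_0$ is the energy of the data.
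2. The momentum equation holds with datum $m_0$, for test functions in $C_c^\infty([0,T)\times\Omega)$.
3. For $b(r)=r$, and for all $b\in C^1([0,\infty))$ with $b'$ compactly supported,
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0\tag{3}$$
holds with datum $b(\rho_0)$, for test functions in $C_c^\infty([0,T)\times\overline\Omega)$.

### Previous results

Lions [12] proved existence for $\gamma\ge9/5$, and Feireisl, Novotný and Petzeltová [6] for $\gamma>3/2$. Their pressure estimate controls $\rho^{\gamma+\theta}$ for $\theta$ up to $2\gamma/3-1$. For smaller $\gamma$, Jiang and Zhang [11] treated spherically symmetric flows. Hu [10] constructed solutions outside an exceptional set for $\gamma>6/5$.

The widest range known to us for general data is due to Hong, Peng and Zhu [9]. Using barycentric optimal transport, they control $\rho^{\gamma+\theta}$ for $\theta<1/6$ and prove existence on $\mathbb T^3$ for $\gamma>4/3$. They remark that their method adapts to other domains. Liu and Zhang [13] obtain compactness and weak solutions on $\mathbb R^3$ from fractional bounds on the momentum.

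For inviscid gases, Serre [15] proved a space-time bound on $p\rho^{1/3}$. His argument uses the positivity of the mass–momentum tensor, which the viscous stress destroys.

### New results

**Theorem 1.** *Let $\gamma>7/6$ and $p=a\rho^\gamma$. For all data (2) there is a pair $(\rho,u)$ on $(0,\infty)\times\Omega$ that is a weak solution for every $T>0$. On $\mathbb T^3$ it also satisfies $\mathcal E'+\mathcal D\le0$ in distributions.*

**Theorem 2.** *Let $\gamma>7/6$ and $\delta\ge0$. Let $(\rho,u)$ be any weak solution with*
$$\operatorname*{ess\,sup}_t\int_\Omega\big(\rho|u|^2+p(\rho)\big)+\|u\|_{L^2H^1}^2\le\Lambda.\tag{4}$$
*Then, for every compact $\mathcal K\subset Q$ and every $0<\theta<1/3$,*
$$\int_{\mathcal K}p(\rho)\rho^\theta\le C(\mathcal K,Q,\theta,\Lambda,a,\gamma,\nu).$$

Theorem 1 settles the existence problem for $7/6<\gamma\le4/3$. This includes the exponent $4/3$ of a polyatomic gas. Theorem 2 doubles the gain in [9] and improves the classical interior gain for all $7/6<\gamma<2$. We do not treat $1<\gamma\le7/6$.

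### Method

Our argument shares a feature with the blow-up criteria of Haspot [8]: integrability of the pressure controls the solution, once pressure and viscosity are combined in the effective flux
$$F=p(\rho)-\nu\operatorname{div}u.$$
Up to a constant factor and its mean, $F$ is the divergence of his effective velocity. It is controlled through a commutator of $u$ with Riesz transforms, which gains a derivative. These objects go back to Hoff, Serre and Lions. Section 4 uses this gain at the level of finite-energy solutions.

The required information on the pressure comes from a new determinant inequality, Theorem 3. As in [15] and [9], we test the equations with convex potentials. We build them in stages, losing a constant at each stage, in the spirit of Guth's induction on scales [7]. Since the pressure dominates the density, the time–time entry of the Hessian can be raised at each stage to the size of its spatial trace. The square of that trace is then controlled by the determinant, and this bounds the viscous term.

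## 2. A determinant inequality with an L² error

Points of $\mathbb R^4$ have coordinates $(t,x)$, indexed by $0,1,2,3$, and $B$ is the closed unit ball. Let $J=\operatorname{diag}(0,1,1,1)$. For symmetric matrices we write $X:Y=\operatorname{tr}(XY)$ and $X[v]=v\cdot Xv$. Matrix inequalities are inequalities of quadratic forms.

**Theorem 3.** *Let $A$ be a symmetric $4\times4$ matrix field on $2B$, with Lipschitz constant at most $L\ge1$ in operator norm. Suppose that, for some $\kappa>0$ and $g\in L^2(2B)$,*
$$A\ge I,\qquad A\ge\kappa A_{00}J,\qquad\int_{2B}(\operatorname{tr}A+g^2)\le\Lambda,$$
*and that*
$$\int A:D^2\Phi=\int g\,\Delta_x\Phi\qquad\text{for all }\Phi\in C_c^\infty(\operatorname{int}2B).\tag{5}$$
*Then, for every $\varepsilon>0$,*
$$\int_B(\det A)^{1/3}\le C(\kappa,\Lambda,\varepsilon)L^\varepsilon.$$

### 2.1. A convex potential

We use the potential of entropic optimal transport. Property (i) below is the self-concordance of log-Laplace transforms, as in Bubeck and Eldan [2].

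**Lemma 4.** *There are absolute constants $c_0\in(0,1)$ and $C$ with the following property. For every probability measure $\sigma$ on $B$ and every $K\ge1$, there is $\Psi\in C^\infty(\mathbb R^4)$ with*
$$\Psi(0)=0,\qquad|\nabla\Psi|\le1,\qquad0<D^2\Psi\le KI,$$
*such that the sets $U_w=\{w':D^2\Psi(w)[w'-w]\le c_0/K\}$ satisfy:*

*(i) $\frac12D^2\Psi(w)\le D^2\Psi(w')\le2D^2\Psi(w)$ for $w'\in U_w$;*

*(ii) $\sigma(U_w)\le CK^{-2}\sqrt{\det D^2\Psi(w)}$.*

*Proof.* The convex $K$-Lipschitz functions $V$ on $B$ with $V(0)=0$ form a compact convex subset of $C(B)$. For such $V$ put
$$\Psi_V(w)=\frac1K\log\int_Be^{Kw\cdot y-V(y)}dy,\qquad\widehat V(y)=\log\int e^{Kw\cdot y-K\Psi_V(w)}d\sigma(w).$$
The function $\widehat V$ is convex and $K$-Lipschitz, and it depends continuously on $V$. By Schauder's theorem, the map $V\mapsto\widehat V-\widehat V(0)$ has a fixed point $V$.

For this $V$, the functions
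$$\pi_w(y)=e^{Kw\cdot y-V(y)-K\Psi_V(w)},\qquad y\in B,$$
are log-concave probability densities. Their $\sigma$-average is $e^{\widehat V-V}$, which is constant. Hence
$$\int\pi_w(y)\,d\sigma(w)=\frac1{|B|}.\tag{6}$$

Let $\Psi=\Psi_V-\Psi_V(0)$. If $\bar y_w$ and $\Sigma_w$ are the mean and covariance of $\pi_w$, then $\nabla\Psi(w)=\bar y_w$ and $D^2\Psi(w)=K\Sigma_w$. This gives the stated bounds on the derivatives.

Fix $w$ and put $Z(y)=\Sigma_w^{-1/2}(y-\bar y_w)$. Let $\mathbb E$ denote expectation under $\pi_w$. The vector $Z$ is log-concave, with mean zero and covariance $I$. Borell's lemma [1] therefore gives $\mathbb Ee^{c_1|Z|}\le2$ for an absolute $c_1>0$.

For $w'\in U_w$ put $\xi=K\Sigma_w^{1/2}(w'-w)$. Then $|\xi|^2\le c_0$ and $\pi_{w'}/\pi_w=e^{\xi\cdot Z}/\mathbb Ee^{\xi\cdot Z}$. If $\sqrt{c_0}\le c_1/2$, the bound $|e^{\xi\cdot Z}-1|\le|\xi||Z|e^{|\xi||Z|}$ yields
$$\mathbb E\Big[(1+|Z|^2)\Big|\frac{\pi_{w'}}{\pi_w}-1\Big|\Big]\le C\sqrt{c_0}.$$
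For small $c_0$, the covariance of $Z$ under $\pi_{w'}$ thus lies between $\frac12I$ and $2I$. This is (i).

The ellipsoid $S=\{|Z|\le4\}$ has $\pi_w$-probability at least $3/4$, by Chebyshev's inequality. For small $c_0$ it has $\pi_{w'}$-probability at least $1/2$. Integrating (6) over $S\cap B$ gives
$$\tfrac12\sigma(U_w)\le|S|/|B|=4^4\sqrt{\det\Sigma_w},$$
which is (ii). ∎

### 2.2. One stage of the induction

For a symmetric matrix $X$ define
$$\tau(X)=\tfrac13\,X:J,\qquad X^\sharp=X+\tau(X)\,e_0\otimes e_0.$$
The map $X\mapsto X^\sharp$ is linear and order preserving, and $\tau(X^\sharp)=\tau(X)$. The hypothesis $A\ge\kappa A_{00}J$ gives
$$A:X^\sharp\le\Big(1+\frac1{3\kappa}\Big)A:X\qquad\text{for }X\ge0.\tag{7}$$

For $H>0$ and $h>0$, let $E(z,H,h)=\{y:H[y-z]\le h\}$. This ellipsoid has volume $|B|h^2/\sqrt{\det H}$. Dilations of an ellipsoid are taken about its centre.

Fix $K\ge1$ and put $\beta=(8K)^{-4}$. A *cell* is a triple $\mathsf c=(E,H,\sigma)$, where $E=E(z,H,h)$ for some $z$ and $h$, $2E\subset2B$, and $\sigma$ is a nonzero positive measure carried by $E$, such that
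$$\det H\ge1,\qquad\sigma(E)\le|E|\det H,\qquad H\ge\tau(H)\,e_0\otimes e_0,\qquad H\ge\beta I.\tag{8}$$

Let $H'$ be the spatial $3\times3$ block of $H$. Its largest eigenvalue is at least $\tau(H)$, and the others are at least $\beta$. Therefore
$$\det H=\det\big(H-\tau(H)e_0\otimes e_0\big)+\tau(H)\det H'\ge\beta^2\tau(H)^2.\tag{9}$$

Define the cost of a cell by
$$W(\mathsf c)=\int_{2E}\Big(A:H+K^5\big(\det H+g^2+\operatorname{tr}A\big)\Big).$$

**Lemma 5.** *For every cell $\mathsf c=(E,H,\sigma)$ there are finitely many cells $\mathsf c_i=(E_i,H_i,\sigma_i)$ with*
$$\sum_i\sigma_i=\sigma,\qquad\operatorname{diam}E_i\le K^{-1/2}\operatorname{diam}E,\qquad\sum_iW(\mathsf c_i)\le C_*W(\mathsf c).$$
*The constant $C_*$ depends only on $\kappa$.*

*Proof.* All constants in this proof depend at most on $\kappa$.

*Step 1: the test function.* The map $w(y)=h^{-1/2}H^{1/2}(y-z)$ sends $E$ onto $B$. Apply Lemma 4 to the image of $\sigma/\sigma(E)$, and put
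$$N(y)=H^{1/2}D^2\Psi(w(y))H^{1/2},\qquad h'=c_0h/K.$$
Then $0<N\le KH$, and $U_{w(y)}$ corresponds to $E(y,N(y),h')$. By Lemma 4(ii) and (8),
$$\sigma\big(E(y,N(y),h')\big)\le C\sigma(E)K^{-2}\sqrt{\frac{\det N(y)}{\det H}}\le Ch'^2\sqrt{\det N(y)}.\tag{10}$$

Fix $0\le\chi\in C_c^\infty(\operatorname{int}2B)$ with $\chi=1$ on $\frac32B$, and let $\Phi(y)=h\,(\chi\Psi)(w(y))$. On $2B$ we have $|\Psi|\le2$ and $|\nabla\Psi|\le1$. Hence
$$D^2\Phi\ge N\mathbf 1_{\frac32E}-CH\mathbf 1_{2E},\qquad|\Delta_x\Phi|\le CK\tau(H)\mathbf 1_{2E}.$$
By (9), $K\tau(H)|g|\le CK^5(\det H+g^2)$. So (5) implies
$$\int_{\frac32E}A:N\le CW(\mathsf c).\tag{11}$$

*Step 2: a larger metric.* Put $M(y)=(N(y)+H+I)^\sharp$. This matrix dominates each of $N(y)$, $H$ and $I$. Since $H^\sharp\le2H$ and $I^\sharp\le2I$,
$$M\le4K(H+I).\tag{12}$$
By (7) and (11),
$$\int_{\frac32E}A:M\le CW(\mathsf c).\tag{13}$$
Write $D(y,r)=E(y,M(y),r^2h')$. As $D(y,1)\subset E(y,N(y),h')$, Lemma 4(i) gives
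$$\tfrac12M(y)\le M(y')\le2M(y)\qquad\text{for }y'\in D(y,1).\tag{14}$$

*Step 3: a covering.* Choose a maximal family of points $y_i\in E$ such that the sets $D(y_i,\frac1{12})$ are disjoint. The family is finite by (12). Put $E_i=D(y_i,\frac14)$.

If $y\in E$, then $D(y,\frac1{12})$ meets some $D(y_i,\frac1{12})$. By (14), $M(y_i)\le4M(y)$, and the triangle inequality gives $y\in E_i$. Thus the $E_i$ cover $E$.

If $y\in2E_i$, then (14) shows that $D(y_i,\frac1{12})$ lies in $D(y,2)$ and has volume at least $|D(y,\frac1{24})|$. So no point lies in more than $48^4$ of the sets $2E_i$.

Since $M\ge H$ and $h'\le h/K$, we also have $2E_i\subset\frac32E$ and $\operatorname{diam}E_i\le K^{-1/2}\operatorname{diam}E$.

*Step 4: the new cells.* Let $\sigma_i$ be the restriction of $\sigma$ to $E_i\setminus\bigcup_{j<i}E_j$. Discard the indices with $\sigma_i=0$. By (10) and $N\le M$,
$$\sigma_i(E_i)\le Ch'^2\sqrt{\det M(y_i)}\le C|E_i|\det M(y_i).\tag{15}$$
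Define $H_i=t_iM(y_i)$, where $t_i>0$ is determined by
$$\det H_i=\det H+\frac{\sigma_i(E_i)}{|E_i|}.\tag{16}$$
By (15) and $H\le M$, we have $t_i\le C$. Also $E_i=E(y_i,H_i,t_ih'/16)$.

The first three conditions in (8) hold for $\mathsf c_i$ by construction. For the fourth, note that the largest eigenvalue of $H$ is at least $1$ and the others are at least $\beta$. Hence $\det(H+I)\le2(2/\beta)^3\det H$, and (12) gives
$$t_i^4\ge\frac{\det H}{(4K)^4\det(H+I)}\ge(8K)^{-4}\beta^3=\beta^4.$$
Since $M\ge I$, it follows that $H_i\ge\beta I$.

*Step 5: the cost.* On $2E_i$ we have $H_i\le CM$, by (14). Bounded overlap and (13) give
$$\sum_i\int_{2E_i}A:H_i\le CW(\mathsf c).$$
Bounded overlap, (16) and (8) give
$$\sum_i|E_i|\det H_i=\det H\sum_i|E_i|+\sigma(E)\le C|E|\det H.$$
The terms containing $g^2+\operatorname{tr}A$ are controlled by bounded overlap alone. ∎

### 2.3. Proof of Theorem 3

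Let $\mathcal I=\int_B(\det A)^{1/3}$ and $d\sigma^0=\mathcal I^{-1}(\det A)^{1/3}\mathbf 1_B\,dy$. Fix an integer $n\ge1$ and take $K=(4L)^{2/n}$. Since $|B|\ge1$, the triple $(B,I,\sigma^0)$ is a cell. Its cost is at most $C(1+\Lambda)K^5$.

Apply Lemma 5 for $n$ generations. The measures of the final cells sum to $\sigma^0$. Their diameters are at most $1/(2L)$, and their total cost is at most $CC_*^n(1+\Lambda)K^5$.

Let $(E,H,\sigma)$ be a final cell with centre $z$, and put $\alpha=\sigma(E)/|E|$. Since $A\ge I$, the Lipschitz bound gives $\frac12A(z)\le A\le2A(z)$ on $E$. As $\sigma\le\sigma^0$, we obtain $\det A(z)\ge c\,\mathcal I^3\alpha^3$. Also $\det H\ge\alpha$. The arithmetic–geometric mean inequality yields
$$\int_EA:H\ge2|E|\big(\det A(z)\det H\big)^{1/4}\ge c\,\mathcal I^{3/4}\sigma(E).$$
Summing over the final cells gives $\mathcal I^{3/4}\le CC_*^n(1+\Lambda)(4L)^{10/n}$. Now choose $n\ge40/(3\varepsilon)$. ∎

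## 3. From the pressure to the momentum

In Sections 3 and 4, $(\rho,u)$ is a weak solution satisfying (4), and $p=p(\rho)$. Constants depend on the solution only through $\Lambda$, and they do not depend on $\delta$. All statements are local, so on the torus we work in coordinate balls.

Let $\eta\ge0$ be a radial mollifier on $\mathbb R^3$, supported in the unit ball and positive for $|x|\le1/2$. Put $\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$, and write $f_\ell=\eta_\ell*f$ for mollification in space.

**Proposition 6.** *Let $\gamma>1$. For every compact $\mathcal K\subset Q$, every $\varepsilon>0$ and all $0<\ell\le\ell_0(\mathcal K)$,*
$$\int_{\mathcal K}p\,(\rho_\ell)^{1/3}\le C_\varepsilon\ell^{-\varepsilon}.$$

*Proof.* Put
$$\mathsf A=\rho\,(1,u)\otimes(1,u)+pJ,\qquad g=\nu\operatorname{div}u.$$
For $\Phi\in C_c^\infty(Q)$, test the continuity equation with $\partial_t\Phi$ and the momentum equation with $\nabla_x\Phi$. Adding the results gives $\int\mathsf A:D^2\Phi=\int g\Delta_x\Phi$.

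Let $\omega\ge0$ be a mollifier supported in $[-1,1]$. Let a tilde denote convolution with
$$k(t,x)=\ell^{-4}\omega(t/\ell^4)\,\eta_{4\ell}(x).$$
Away from $\partial Q$, the pair $A=\widetilde{\mathsf A}+I$ and $\tilde g$ satisfies (5). Moreover $A\ge I$, and $A$ has Lipschitz constant at most $C\ell^{-11}$. With $\kappa=\min(a,\frac12)$ we have $p+1\ge\kappa(\rho+1)$, so
$$A\ge(\tilde p+1)J\ge\kappa A_{00}J.$$

Since $A-\tilde pJ\ge0$, the Schur complement of $A_{00}=1+\tilde\rho$ is at least $\tilde pI_3$. Thus $\det A\ge(1+\tilde\rho)\tilde p^3$.

Let $\mathcal K'\subset Q$ be a compact neighbourhood of $\mathcal K$. Cover it by finitely many closed balls whose doubles lie in $Q$. After rescaling each ball to $B$, Theorem 3 gives
$$\int_{\mathcal K'}\tilde p\,(1+\tilde\rho)^{1/3}\le C_\varepsilon\ell^{-\varepsilon}.\tag{17}$$

The continuity equation and (4) give $|\partial_t\rho_{4\ell}|\le C\ell^{-4}$. So, if $|t'-t|\le\ell^4$ and $|x'-x|\le\ell$, then
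$$\rho_\ell(t,x)\le C\rho_{4\ell}(t,x')\le C\big(1+\tilde\rho(t',x')\big).$$
These points $(t',x')$ carry a fixed fraction of the mass of the kernel. Hence, for $z\in\mathcal K$,
$$\rho_\ell(z)^{1/3}\le C\int_{\mathcal K'}k(z'-z)\big(1+\tilde\rho(z')\big)^{1/3}dz'.$$
Multiply by $p(z)$, integrate over $\mathcal K$, and use (17). ∎

From now on $\gamma>7/6$. Then $q:=\gamma+\frac13>\frac32$, so we can fix $d$ and $s$ with
$$1<d<3-\frac3q,\qquad\frac{3-d}2<s<1.$$
This is the only use of the restriction on $\gamma$.

**Proposition 7.** *For every compact $\mathcal K\subset Q$ and every $w\in L^2(0,T;H^s(\mathbb R^3))$,*
$$\int_{\mathcal K}|\rho u|\,|w|\le C\|w\|_{L^2H^s}.\tag{18}$$

*Proof.* We may assume $\mathcal K=[t_1,t_2]\times U$. Let $U'\subset\Omega$ be a compact neighbourhood of $U$. For $x\in U$ and small $r$, let $\mathfrak m=\int_{B_r(x)}\rho(t)$.

On $B_r(x)$ we have $\rho_{4r}\ge c\,\mathfrak m r^{-3}$. By Jensen's inequality, $\int_{B_r(x)}p\ge cr^3(\mathfrak m r^{-3})^\gamma$. Therefore
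$$(\mathfrak m r^{-d})^q\le Cr^{3q-3-dq}\int_{U'}p\,(\rho_{4r})^{1/3}dx.$$
The power of $r$ on the right is positive. By Proposition 6, the sum of the right side over small dyadic $r$ is bounded in $L^1(t_1,t_2)$. Larger radii are controlled by the total mass. We obtain a function $\mathcal M$ with $\|\mathcal M\|_{L^q(t_1,t_2)}\le C$ such that
$$\int_{U\cap B_r(x)}\rho(t)\le\mathcal M(t)\,r^d\qquad(x\in\mathbb R^3,\ 0<r\le1).\tag{19}$$

Fix $t$, and let $w=\sum_{j\ge0}w^j$ be an inhomogeneous Littlewood–Paley decomposition. There is an even Schwartz function $\psi$ such that $w^j=\psi^j*w^j$, where $\psi^j=2^{3j}\psi(2^j\cdot)$. Hence $|w^j|^2\le C|\psi^j|*|w^j|^2$.

Tiling $\mathbb R^3$ by cubes of side $2^{-j}$ and using (19), we get
$$\big\||\psi^j|*(\rho\mathbf 1_U)\big\|_\infty\le C\mathcal M\,2^{(3-d)j}.$$
Consequently
$$\Big(\int_U\rho|w|^2\Big)^{1/2}\le C\mathcal M^{1/2}\sum_j2^{(3-d)j/2}\|w^j\|_2\le C\mathcal M^{1/2}\|w\|_{H^s}.$$
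Now (18) follows from (4) and the Cauchy–Schwarz inequality in $x$ and then in $t$. ∎

## 4. The effective flux

The next lemma is a quantitative form of the weak continuity of $F=p-\nu\operatorname{div}u$. Its proof uses a single-scale version of the commutator in [8, §3].

**Lemma 8.** *Let $\zeta\in C_c^\infty(Q)$, and let $b\in C^1([0,\infty))$ have compactly supported derivative. Put $f=\zeta b(\rho)$ and $\|b\|_*=\sup_r(|b(r)|+r|b'(r)|)$. Then, for $0<\ell\le\ell_0(\zeta)$,*
$$\Big|\int_QF\,(f-f_\ell)\Big|\le C_\zeta\|b\|_*\,\ell^{1-s}.$$

*Proof.* By (3), $\partial_tf+\operatorname{div}(fu)=G$, where
$$G=b(\rho)(\partial_t\zeta+u\cdot\nabla\zeta)+\zeta\big(b(\rho)-\rho b'(\rho)\big)\operatorname{div}u.$$
Thus $\|f\|_{L^\infty}+\|G\|_{L^2(Q)}\le C\|b\|_*$.

The function $\eta_{1/2}-\eta$ is radial and has integral zero. By Newton's theorem, it equals $\Delta\Theta$ for a smooth $\Theta$ supported in the unit ball. Put $\Theta^\ell=\ell^{-1}\Theta(\cdot/\ell)$. Then
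$$\Delta\Theta^\ell=\eta_{\ell/2}-\eta_\ell,\qquad\|D^j\Theta^\ell\|_{L^1}\le C_j\ell^{2-j}.$$

Let $\varphi=\nabla\Theta^\ell*f$. This field has compact support in $Q$ and bounded spatial derivatives, and $\partial_t\varphi\in L^2L^\infty$. By mollification in time, it is admissible in the momentum equation. Since it is a gradient, we obtain
$$\int_QF\,(f_{\ell/2}-f_\ell)=-\int_Q\rho u\cdot w,\qquad w=\partial_t\varphi+u\cdot\nabla\varphi.\tag{20}$$

The equation for $f$ gives
$$w(x)=\nabla\Theta^\ell*G(x)+\int D^2\Theta^\ell(x-y)\big(u(x)-u(y)\big)f(y)\,dy.$$
Differentiating the integral produces $(D^2\Theta^\ell*f)\nabla u$ and a similar integral with kernel $D^3\Theta^\ell$. Locally, $\|u-u(\cdot-y)\|_2\le|y|\|\nabla u\|_2$. Minkowski's inequality therefore yields
$$\ell^{-1}\|w\|_{L^2(Q)}+\|\nabla w\|_{L^2(Q)}\le C\big(\|G\|_{L^2(Q)}+\|f\|_\infty\|\nabla u\|_{L^2(Q)}\big)\le C\|b\|_*.$$

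By interpolation, $\|w\|_{L^2H^s}\le C\|b\|_*\ell^{1-s}$. By Proposition 7, the same bound holds for (20). Sum over the scales $2^{-j}\ell$, $j\ge0$. The sum telescopes to $\int F(f-f_\ell)$, because $F\in L^1$ and $f\in L^\infty$. ∎

**Proof of Theorem 2.** Take $0\le\zeta\le1$ with $\zeta=1$ on $\mathcal K$. Fix a smooth function $0\le\phi\le1$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For $R\ge1$, let $b(r)=R^{1/3}\phi(r/R)$.

Then $\|b\|_*\le CR^{1/3}$ and $0\le f\le\rho^{1/3}$. In particular $\|f\|_{L^2(Q)}\le C$, and $f_\ell\le(\rho_\ell)^{1/3}$ by Jensen's inequality.

Choose $\ell=\ell_0R^{-1/(3(1-s))}$ with a fixed small $\ell_0$. Lemma 8 and Proposition 6 give, for every $\varepsilon>0$,
$$R^{1/3}\int_{\mathcal K\cap\{\rho\ge2R\}}p\le\int pf\le\int pf_\ell+2\nu\|\operatorname{div}u\|_2\|f\|_2+C\le C_\varepsilon R^\varepsilon.$$
Take $\varepsilon<\frac13-\theta$, multiply by $R^{\theta-1/3}$, and sum over dyadic $R$. The set $\{\rho\le2\}$ is controlled by (4). ∎

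## 5. Proof of Theorem 1

By [6] we may assume $7/6<\gamma\le3/2$. Steps 4–6 below follow Feireisl's argument [4, 6]. We give the details to show that no further restriction on $\gamma$ is needed.

**Step 1: approximation.** We use the following classical existence theorem ([6], [5], [14, Chapter 7]; for the periodic construction see also [9]):

> If $p\in C^1([0,\infty))$, $p(0)=0$ and $cr^2\le p'(r)\le C(1+r^2)$ with $c>0$, then finite-energy data admit a weak solution on any finite time interval. It also satisfies $\mathcal E'+\mathcal D\le0$ in distributions.

Apply it on $(0,n)$, with
$$p_n(r)=ar^\gamma+n^{-4}r^3,\qquad(\rho_{0n},m_{0n})=(\rho_0,m_0)\mathbf 1_{\{\rho_0\le n\}}.$$
Call the solutions $(\rho_n,u_n)$ and put $m_n=\rho_nu_n$. The data converge in $L^1$, and their energies converge to $\mathcal E_0$. We fix $T$; a diagonal subsequence then handles all $T$.

The energy inequality and Poincaré's inequality give (4) uniformly for large $n$. On the torus we also need to control the mean of $u_n$. Conservation of mass and the $L^\gamma$ bound give $\rho_n\ge c$ on a set of measure at least $c$, and this implies
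$$\|u_n\|_2\le C\big(\|\nabla u_n\|_2+\|\sqrt{\rho_n}u_n\|_2\big).$$

For $k\in\mathbb N$ let $T_k(r)=kT_1(r/k)$. Here $T_1$ is smooth and concave, with $T_1(r)=r$ for $r\le1$ and $T_1(r)=2$ for $r\ge3$. Write $P(r)=ar^\gamma$.

Along a subsequence, $u_n\rightharpoonup u$ in $L^2H^1_0$. Also $\rho_n\rightharpoonup\rho$ in $L^\infty L^\gamma$ and $m_n\rightharpoonup m$ in $L^\infty L^{2\gamma/(\gamma+1)}$, weakly-$*$. Bars denote weak limits, so that $T_k(\rho_n)\rightharpoonup\overline{T_k}$, for example.

By Theorem 2, $P(\rho_n)$ is bounded in $L^r_{\rm loc}(Q)$ for some $r>1$. Splitting at $\rho_n=R$ and using Theorem 2 again shows that $n^{-4}\rho_n^3\to0$ in $L^1_{\rm loc}(Q)$.

**Step 2: momentum and convection.** Let $v_n$ be $m_n$ or $T_k(\rho_n)$, with weak limit $v$. For $\zeta\in C_c^\infty(Q)$ and fixed small $\ell$, the equations bound $\partial_t(\zeta v_n)_\ell$ in $L^2L^\infty$. By the Arzelà–Ascoli theorem,
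$$(\zeta v_n)_\ell\to(\zeta v)_\ell\quad\text{uniformly}.\tag{21}$$
Locally $\|u_n-(u_n)_\ell\|_{L^2L^2}\le C\ell$, so (21) gives $T_k(\rho_n)u_n\rightharpoonup\overline{T_k}u$ in $L^2(Q)$.

From (4) we have
$$\|\rho_n-T_k(\rho_n)\|_1\le Ck^{1-\gamma},\qquad\|m_n-T_k(\rho_n)u_n\|_1\le Ck^{(1-\gamma)/2}.\tag{22}$$
Hence $\overline{T_k}\to\rho$ and $\overline{T_k}u\to m$ in $L^1(Q)$ as $k\to\infty$. So $m=\rho u$, and the continuity equation holds in the limit.

By weak lower semicontinuity, (18) holds for $m$ as well as for $m_n$. Locally $\|u_n-(u_n)_\ell\|_{L^2H^s}\le C\ell^{1-s}$. Therefore
$$\int\zeta\,m_n\otimes u_n=\int(\zeta m_n)_\ell\otimes u_n+O(\ell^{1-s})$$
uniformly in $n$, and the same holds for $(m,u)$. By (21),
$$\rho_nu_n\otimes u_n\to\rho u\otimes u\quad\text{in distributions on }Q.\tag{23}$$

**Step 3: the effective flux.** Apply Lemma 8 with $b=T_k$. Let $n\to\infty$ using (21), and then let $\ell\to0$. We obtain
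$$\Gamma_k:=\overline{PT_k}-\overline P\;\overline{T_k}=\nu\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big)\quad\text{a.e. in }Q.\tag{24}$$

**Step 4: a bound on oscillations.** Let $O_k$ be the weak-$*$ limit of $|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}$. Pointwise,
$$a|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}\le\big(P(\rho_n)-P(\rho)\big)\big(T_k(\rho_n)-T_k(\rho)\big).$$
The right side converges weakly in $L^1_{\rm loc}$ to $\Gamma_k+(\overline P-P(\rho))(\overline{T_k}-T_k(\rho))$. The last product is nonpositive, because $P$ is convex and $T_k$ is concave. Thus $aO_k\le\Gamma_k$.

By lower semicontinuity, $\|\overline{T_k}-T_k(\rho)\|_{\gamma+1}^{\gamma+1}\le\int_QO_k$. Integrating (24) and using $\gamma+1>2$, we find
$$a\int_QO_k\le\nu\lim_n\int_Q\big(T_k(\rho_n)-\overline{T_k}\big)\operatorname{div}u_n\le C\Big(\int_QO_k\Big)^{1/(\gamma+1)}.$$
Hence
$$\sup_k\int_QO_k<\infty.\tag{25}$$
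Interpolation between $L^1$ and $L^{\gamma+1}$ then gives
$$\|\overline{T_k}-T_k(\rho)\|_{L^2(Q)}\to0\qquad(k\to\infty).\tag{26}$$

**Step 5: renormalization.** Passing to the limit in (3) with $b=T_k$ gives
$$\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}u)=S_k:=\overline{(T_k-\rho T_k')\operatorname{div}u},$$
with datum $T_k(\rho_0)$. Extend all functions by zero outside $\Omega$. For $t<0$, set $\overline{T_k}=T_k(\rho_0)$, $u=0$ and $S_k=0$.

Since $\overline{T_k}$ is bounded and $u\in L^2H^1$, the DiPerna–Lions lemma [3] applies. It shows that $\overline{T_k}$ satisfies (3) with right side $b'(\overline{T_k})S_k$.

Suppose $b'=0$ on $[R,\infty)$, and let $Q_k=Q\cap\{\overline{T_k}\le R\}$. Since $0\le T_k(r)-rT_k'(r)\le T_k(r)\mathbf 1_{\{r\ge k\}}$,
$$\|b'(\overline{T_k})S_k\|_1\le C\limsup_n\big\|T_k(\rho_n)\mathbf 1_{\{\rho_n\ge k\}}\big\|_{L^2(Q_k)}.$$
The functions on the right have $L^1$ norm at most $Ck^{1-\gamma}$. On $Q_k$ they are bounded by $|T_k(\rho_n)-\overline{T_k}|+R$. By (25), the upper limit of their $L^{\gamma+1}(Q_k)$ norms is therefore bounded independently of $k$.

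By interpolation, $b'(\overline{T_k})S_k\to0$ in $L^1$. Letting $k\to\infty$ proves (3) for $(\rho,u)$, including the initial datum.

**Step 6: strong convergence of the density.** Let $L_k(r)=r\int_1^rT_k(y)y^{-2}dy$. This function is convex, is affine for large $r$, and satisfies $rL_k'-L_k=T_k$. It is admissible in (3), as one sees by using $L_k(\cdot+\varepsilon)$ and letting $\varepsilon\to0$.

Use (3) with $b=L_k$ and test functions depending only on $t$, both for $\rho_n$ and for $\rho$. Subtract the two identities, let $n\to\infty$, and use (24). For a.e. $t$,
$$\int_\Omega\big(\overline{L_k}-L_k(\rho)\big)(t)+\frac1\nu\int_0^t\!\!\int_\Omega\Gamma_k=\int_0^t\!\!\int_\Omega\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u.$$
The first term is nonnegative by convexity. By (26) and $aO_k\le\Gamma_k$, it follows that $\int_QO_k\to0$. Together with (22), this gives
$$\limsup_n\|\rho_n-\rho\|_{L^1(Q)}\le C\Big(\int_QO_k\Big)^{1/(\gamma+1)}+Ck^{1-\gamma}\longrightarrow0\qquad(k\to\infty).$$

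**Step 7: conclusion.** By Step 6 and Theorem 2, $p_n(\rho_n)\to a\rho^\gamma$ in $L^1_{\rm loc}(Q)$. With (23), this gives the momentum equation in $Q$. The convective and pressure terms are bounded in $L^\infty L^1$. So the convergence extends to test functions that do not vanish at $t=0$, and the datum is $m_0$.

The energy is a convex, lower semicontinuous functional of $(\rho,m)$, and so is the dissipation as a functional of $\nabla u$. Integrate the approximate energy inequalities against nonnegative functions of $t$ and pass to the limit. This gives $\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E_0$ for a.e. $t$.

On $\mathbb T^3$, (23) and the convergence of the pressure show that the approximate energies converge to $\mathcal E$ in distributions on $(0,T)$. The inequality $\mathcal E'+\mathcal D\le0$ therefore passes to the limit as well. ∎
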